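\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Hh{\mathbb{H}}
\newcommand\Pp{\mathbb{P}}
\newcommand\Oh{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cN{\mathcal{N}}
\newcommand\cF{\mathcal{F}}
\newcommand\tX{\widetilde X}
\newcommand\one{\mathbf{1}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\hgt{ht}
\DeclareMathOperator\Op{Op}
\DeclareMathOperator\vol{vol}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thm}{Theorem}
\numberwithin{equation}{section}

\title{Spectral gaps for negatively curved surfaces with cusps}
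\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider surfaces of variable negative curvature whose ends are hyperbolic cusps and funnels. Suppose that there is a funnel, or that the wave equation is damped on some open set. We show that a strip below the real axis contains only finitely many resonances, and that the cutoff resolvent is polynomially bounded there. This extends theorems of Tao and of Dyatlov-Jin-Nonnenmacher to surfaces with cusps. The main tool is an uncertainty principle for a class of sets which are not porous.
\end{abstract}

\maketitle
\addtocounter{section}{1}

A scattering system has an essential spectral gap if some strip below the real axis contains only finitely many resonances. On negatively curved surfaces such a gap is known to exist however large the trapped set is, provided that waves can escape or be absorbed and that there are no cusps. A cusp makes the trapped set noncompact, and it destroys the porosity on which the known proofs depend.

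\medskip\noindent\textbf{Example.} Take a hyperbolic pair of pants with one cusp and two funnels, and let $a=0$. Or take the thrice punctured sphere, and let $a\ge0$ be any nonzero bump function. In either case, change the metric on a compact set in any way that keeps the curvature negative.
\medskip

More generally, let $(X,g)$ be a complete surface of negative curvature whose ends are hyperbolic cusps and funnels (see \S\ref{s:ass}). Let $\Delta\ge0$ be its Laplacian, and let $a\in C_0^\infty(X;[0,\infty))$. The resolvent of the wave operator $\partial_t^2+2a\partial_t+\Delta-1/4$ is
\[
R(\sigma)=(\Delta-1/4-2i\sigma a-\sigma^2)^{-1},\qquad \im\sigma>1/2.
\]
Between cutoffs it continues meromorphically to $\C$, and its poles are the resonances.

\begin{thm}
Suppose that $X$ has a funnel or that $a\not\equiv0$. Then there are $\beta,M_0>0$ with the following property. For each $\chi\in C_0^\infty(X)$ there is $M_1$ such that $\chi R(\sigma)\chi$ has no poles in $\{|\re\sigma|\ge M_1,\ \im\sigma\ge-\beta\}$, and
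\begin{equation}\label{e:main}
\|\chi R(\sigma)\chi\|_{L^2(X)\to L^2(X)}\le M_1|\sigma|^{-1+M_0|\im\sigma|}\log|\sigma|
\end{equation}
when $|\re\sigma|\ge M_1$ and $-\beta\le\im\sigma\le0$.
\end{thm}

Gaps for hyperbolic trapping were first obtained under a pressure condition, by Ikawa \cite{I} and Nonnenmacher-Zworski \cite{NZ}. Zworski \cite[Conjecture 3]{Z2} asked whether this condition can be dropped. Using the fractal uncertainty principle introduced by Dyatlov-Zahl \cite{DZ}, Bourgain-Dyatlov \cite{BD} removed it for convex cocompact hyperbolic surfaces; see Cohen-Dyatlov \cite{CD1} for recent explicit gaps. Tao \cite{T}, building on Vacossin \cite{V}, proved \eqref{e:main} for negatively curved, even asymptotically hyperbolic surfaces. For damped waves on closed surfaces the gap is due to Jin \cite{J} in constant curvature and to Dyatlov-Jin-Nonnenmacher \cite{DJN} in variable curvature. All of these works have a compact trapped set.

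Less is known when there are cusps. In constant curvature the pressure condition then fails for every nonelementary group, because the critical exponent exceeds $1/2$ \cite{Be}. In infinite volume, Cardoso-Vodev \cite{CV} give an exponentially thin resonance free region, and Datchev \cite{D} gives strips when no geodesic is trapped. The region of Li-Pan \cite{LP} lies near the first resonance, and the regions of Bonthonneau \cite{Bo} lie far from the real axis. Escape of mass on finite area surfaces of constant curvature is the subject of a recent preprint of Cohen-Li-Tao \cite{CLT}; see also the nonlinear uncertainty principle of Cohen-Dyatlov \cite{CD2}. To our knowledge, neither case of the Theorem was known for negatively curved surfaces with cusps.

The difficulty is the following. The geodesics which survive in the future form a set $\cX$ on an unstable horocycle, and those which survive in the past form a set $\cY$ on a stable horocycle. At the scales which correspond to a cusp excursion, such a set first looks like a point and then like an interval. There is no uncertainty principle for a point and an interval. So the usual arguments gain nothing when an excursion in $\cX$ is matched by one in $\cY$, one Ehrenfest time earlier. We show that in this case the nonlinearity of the passage through the cusp gives a power gain. We treat all other configurations by a compactness argument based on Beurling's gap theorem. As a result, $\beta$ is not effective.

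In \S\ref{s:prelim} we collect facts about the geodesic flow and the semiclassical calculus. In \S\ref{s:reduce} we reduce the Theorem to a bound for products of propagators and cutoffs. The ends are removed by discarding outgoing remainders, as in Datchev-Vasy \cite{DV} and \cite{D}. The products are sorted by the number of damped factors, as in \cite{J,DJN}, following an idea of Anantharaman \cite{A}.

In \S\ref{s:model} we prove the uncertainty principle, which concerns the ordinary Fourier transform on $\R$. We use a continuous form of the submultiplicativity of Dyatlov-Jin \cite{DJ}. We do not assume the porous case \cite{BD}, for which another short proof was recently given by Badalucco-Franchi \cite{BF}. In \S\ref{s:sets} we check that the sets of surviving geodesics satisfy our hypotheses.

In \S\ref{s:words} we pass from the surface to the line. As in \cite{DJN,V}, we propagate for local Ehrenfest times, and we work in boxes so small that the stable and unstable foliations are effectively linear. In \S\ref{s:app} we give applications to wave decay and local smoothing.

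\section{Preliminaries}\label{s:prelim}

The letters $C$ and $c$ denote positive constants whose values are allowed to vary. The parameter $h>0$ is small, and $\Lambda=\log(1/h)$.

\subsection{Assumptions}\label{s:ass}
The surface $(X,g)$ is smooth, complete, connected and oriented, and its curvature $K$ is negative everywhere. Outside a compact set it is a finite, possibly empty, union of \emph{cusps} and \emph{funnels},
\[
\big([0,\infty)\times\R/\Z,\ dr^2+l^2e^{-2r}d\theta^2\big),\qquad
\big([r_0,\infty)\times\R/\Z,\ dr^2+l^2\cosh^2r\,d\theta^2\big),
\]
where $l>0$ and $r_0\ge0$ depend on the end. Let $\hgt$ be the function which equals $r$ in the cusps and $0$ elsewhere. Write $X=\Gamma\backslash\tX$, where $\tX$ is the universal cover. The curvature of $\tX$ is pinched and all its derivatives are bounded.

\subsection{Horocycles}
Let $k^u,k^s\colon S\tX\to[1/C,C]$ be the curvatures of the unstable and stable horocycles. Along geodesics, $k^u$ and $-k^s$ solve $k'+k^2+K=0$. Hence $(\log(k^u+k^s))'=k^s-k^u$, and on every geodesic segment
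\begin{equation}\label{e:us}
\textstyle\int k^u=\int k^s+\Oh(1).
\end{equation}
The functions $k^u$ and $k^s$ are uniformly Lipschitz \cite{H}. Indeed, $k^u=\lim_{T\to\infty} k_T(0)$, where $k_T$ is the solution with $k_T(-T)=1$. Differentiating the equation with respect to the initial vector and using \eqref{e:us} gives
\[
|dk_T(0)|\le C\int_{-T}^0\exp\Big(\int_s^0(k^s-2k^u)\Big)ds\le C.
\]

For $v\in S\tX$ let $v(x)$, $x\in\R$, be the unstable horocycle through $v$, parametrized by arclength in $\tX$. Let $v(x,s)$ be its image under the geodesic flow at time $s$. The flow multiplies arclength by $e^{\tau}$, where
\[
\tau(x,s)=\int_0^sk^u(v(x,s'))\,ds'.
\]
We call $\tau$ the \emph{expansion time}. Because $k^u$ is Lipschitz,
\begin{equation}\label{e:dtau}
\partial_x\tau=\Oh(1+e^\tau).
\end{equation}
In particular $\partial_xe^{-\tau}$ is bounded for $s\ge0$. It follows that if $t\ge0$, $|x-x'|\le e^{-t}$ and $\tau(x,s)\le t$, then
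\begin{equation}\label{e:dist}
|\tau(x,s)-\tau(x',s)|\le C,\qquad d(v(x,s),v(x',s))\le Ce^{\tau(x,s)}|x-x'|.
\end{equation}
Conversely, distance along a horocycle is bounded in terms of distance in $\tX$ \cite[\S4]{HI}. So for $s\ge0$,
\begin{equation}\label{e:conv}
d(v(x,s),v(x',s))=\Oh(1)\quad\Longrightarrow\quad |x-x'|=\Oh(e^{-\tau(x,s)}).
\end{equation}

\subsection{Dynamics in the ends}
Along a geodesic in a cusp, either $r=\mathrm{const}-\log\cosh(s-s_*)$ or $r=\mathrm{const}\pm s$. Also $(\log(1+k^u))'=1-k^u$ there, so in a cusp the expansion time elapsed equals the time elapsed up to $\Oh(1)$. Define
\[
H_x(t)=\dist\big(t,\{\tau(x,s)\colon \hgt v(x,s)=0\}\big).
\]
These two facts give
\begin{equation}\label{e:ht}
H_x(\tau(x,s))=\hgt v(x,s)+\Oh(1).
\end{equation}

\begin{lem}\label{l:hole}
If $X$ has a funnel, let $O$ be the union over all funnels of the sets $\{r>r'\}$, for some $r'$. Otherwise let $O\subset X$ be any nonempty open set. Let $\mathcal K\subset SX$ be compact and let $c>0$. Then for all sufficiently large $s$ and all $v\in\mathcal K$, there is $x\in[-c,c]$ such that $v(x,s)$ lies over $O$.
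\end{lem}

\begin{proof}
By compactness it is enough to treat $v$ near a given vector. If there is a funnel, the limit set of $\Gamma$ is a proper subset of the circle at infinity, and hence is nowhere dense \cite{E1}. So some $v(x)$ with $|x|<c$ has its forward endpoint outside the limit set. This geodesic tends to infinity in a funnel, and so do all nearby ones.

If there is no funnel, then $X$ has finite area and its geodesic flow is topologically mixing \cite{E2}. Take an open set $O'\Subset O$. By the local product structure there is a neighborhood $U$ of the given vector such that, for each $v\in U$, every forward orbit from $U$ stays within $\dist(O',X\setminus O)/2$ of the orbit of some $v(x)$ with $|x|\le c$. By mixing, the image of $U$ at time $s$ meets $SO'$ for all large $s$.
\end{proof}

\subsection{The resolvent}\label{s:res}
For $a=0$ the cutoff resolvent continues meromorphically to $\C$ with poles of finite rank \cite{GZ,M}. The case of general $a$ follows by analytic Fredholm theory. Taking imaginary parts of the quadratic form gives
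\begin{equation}\label{e:upper}
\|R(\sigma)\|\le(2|\re\sigma|\im\sigma)^{-1},\qquad \im\sigma>0,\ \re\sigma\ne0.
\end{equation}

Fix $r_1$, larger than every $r_0$, such that $a=0$ on $\{r\ge r_1\}$ in every end. Let $u=R(\sigma)f$, where $f$ has compact support, $\im\sigma\ge-1/4$, and $\sigma$ is not a pole. The following descriptions of $u$ are clear for $\im\sigma>1/2$ and persist by analytic continuation.

In a cusp, beyond the supports of $a$ and $f$, the zeroth Fourier mode of $u$ in $\theta$ is a multiple of $e^{(1/2+i\sigma)r}$. The other modes are given by $K$-Bessel functions and are square integrable.

In a funnel, let $\chi_F(r)$ be smooth, equal to $0$ for $r\le r_1$ and to $1$ for $r\ge r_1+1$. Then
\begin{equation}\label{e:funnel}
\chi_Fu=R_F(\sigma)\big(\chi_Ff+[\Delta,\chi_F]u\big),
\end{equation}
where $R_F$ is the resolvent of the full hyperbolic cylinder. Its kernel is the sum over a cyclic group of the resolvent kernel of $\Hh^2$, which at distance $d$ equals
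\begin{equation}\label{e:kernel}
\frac{e^{(i\sigma-1/2)d}}{2\pi}\int_0^\infty\frac{e^{i\sigma t}\,dt}{\sqrt{(e^t-1)(1-e^{-2d-t})}}.
\end{equation}
The integral is $\Oh(1+|\log d|)$. For $d\ge1$ it is bounded together with its derivatives in $d$. These bounds are uniform in $\sigma$.

\subsection{Semiclassical operators}\label{s:ops}
We use the calculus of \cite{Z1} on $\tX$, where it holds uniformly in normal coordinate charts. We quantize using the exponential map, so that $\Op$ commutes with $\Gamma$. Symbols of class $S_\delta$, $\delta<1/2$, lose a factor $h^{-\delta}$ with each derivative.

An operator has \emph{range} $D$ if its kernel is supported within distance $D$ of the diagonal. We arrange that $\Op(b)$ has range $1$. A $\Gamma$-invariant operator $T$ of range $D$ acts on functions on $X$, and
\begin{equation}\label{e:descend}
\|T\|_{L^2(X)\to L^2(X)}\le Ce^{CD}\sup_{z\in\tX}\|\one_{B(z,1)}T\|_{L^2(\tX)\to L^2(\tX)}.
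\end{equation}
To see this, bound the norm of $Tu$ on $B(z,1)$ by that of $u$ on $B(z,D+1)$. Then integrate in $z$, using $\int_X\|u\|^2_{L^2(B(z,s))}dz=\int_X\vol B(z,s)\,|u(z)|^2dz$, where the balls are taken in $\tX$.

By complex conjugation we may assume $\re\sigma>0$. For $-1/4\le\im\sigma\le1$ put
\[
h=1/\re\sigma,\qquad \omega=h\sigma,\qquad Q=h^2(\Delta-1/4)-2ih\omega a.
\]
Take $\psi_0\in C_0^\infty((1/2,2);[0,1])$ equal to $1$ near $1$. Define $M$ by multiplying the kernel of $e^{-iQ/2h}\Op(\psi_0(|\xi|))$ on $\tX$ by a smooth function of the distance which is $1$ on $[0,3]$ and $0$ on $[4,\infty)$. Then $M$ is a $\Gamma$-invariant Fourier integral operator of range $4$. It quantizes $\Phi_1$, where $\Phi_t$ is the Hamiltonian flow of $|\xi|^2/2$, and its principal symbol has modulus $\psi_0\exp(-\int_0^1a\circ\Phi_t\,dt)$.

If $u=R(\sigma)f$, then $(Q-\omega^2)u=h^2f$. The elliptic estimate and Duhamel's formula, applied to a cutoff of $u$ to $B(z,9)$, give
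\begin{equation}\label{e:Mu}
\|u-e^{i\omega^2/2h}Mu\|_{L^2(B(z,1))}\le C\|f\|_{L^2(B(z,10))}+\Oh(h^\infty)\|u\|_{L^2(B(z,10))}.
\end{equation}
Note that $|e^{i\omega^2/2h}|=e^{-\im\sigma}$.

Finally, let $\zeta$ be a function on $X$ which is bounded with all derivatives. If the principal symbol of $\zeta M$ has modulus at most $1$, then
\begin{equation}\label{e:contr}
\|\zeta M\|_{L^2(X)\to L^2(X)}\le1+o(1).
\end{equation}
Indeed, for each $\eps>0$ we can write $1+\eps-(\zeta M)^*\zeta M=S^*S+\Oh(h)$ with $S$ invariant and of bounded range, and apply \eqref{e:descend} to the remainder.

\section{Reduction to an estimate for products of propagators}\label{s:reduce}

Put $r_2=r_1+100$. Let $X_s$ be $X$ with the sets $\{r>r_2+s\}$ removed from the funnels and the sets $\{r>3\Lambda+s\}$ removed from the cusps. Take $\zeta\in C^\infty(X;[0,1])$ equal to $1$ on $X_0$ and supported in $X_1$, with derivatives bounded independently of $h$.

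We split $\zeta=\zeta_0+\zeta_1$. If $X$ has a funnel, let $\zeta_1=0$. Otherwise let $\zeta_1\in C_0^\infty(\{a>0\};[0,1])$ equal $1$ on one disc and $0$ on another. In both cases there are $\delta_0>0$ and sets $O_0,O_1$ as in Lemma \ref{l:hole}, independent of $h$, such that
\begin{equation}\label{e:holes}
\dist(O_i,\supp\zeta_i)\ge3\delta_0.
\end{equation}
The Theorem will follow from the next estimate, which is proved in \S\ref{s:words}.

\begin{prop}\label{p:word}
There are $C_1,\beta_1>0$ such that, for small $h$, for $n=\lfloor C_1\Lambda\rfloor$, and for all $i_1,\dots,i_n\in\{0,1\}$,
\[
\|\zeta_{i_n}M\cdots\zeta_{i_1}M\|_{L^2(X)\to L^2(X)}\le h^{\beta_1}.
\]
\end{prop}

\subsection{The damping}
We first deduce that, for some $\beta_2>0$,
\begin{equation}\label{e:power}
\|(\zeta M)^n\|\le h^{\beta_2}.
\end{equation}
There is nothing to prove if $\zeta_1=0$. Otherwise, $\int_0^1a\circ\Phi_t\,dt\ge c$ on trajectories with speed in $[1/2,2]$ which end over $\supp\zeta_1$. By \eqref{e:contr},
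\[
\|((\zeta_0+z\zeta_1)M)^n\|\le h^{-o(1)}\qquad\text{for }|z|=e^c.
\]
By Cauchy's estimate, the sum of the products with exactly $k$ factors $\zeta_1$ has norm at most $e^{-ck}h^{-o(1)}$. We use this for $k\ge\eps n$. If $\eps$ is small, there are at most $h^{-\beta_1/2}$ products with $k<\eps n$, and Proposition \ref{p:word} applies to each. This proves \eqref{e:power}.

\subsection{The ends}
\begin{proof}[Proof that \eqref{e:power} implies the Theorem]
Let $\beta=\min\{1/4,\beta_2/(2C_1)\}$, and suppose that $-\beta\le\im\sigma\le1$ and that $\sigma$ is not a pole. Let $u=R(\sigma)f$ with $\supp f\subset\supp\chi$, and write $\|u\|_s=\|u\|_{L^2(X_s)}$. We claim that
\begin{gather}
\|\chi u\|+\|u\|_{50}\le Ch^{-1}\|u\|_{-50}+C\|f\|,\label{e:ends1}\\
\|(\zeta M)^3(1-\zeta)u\|\le\Oh(h^\infty)\|u\|_{-50}+C\|f\|.\label{e:ends2}
\end{gather}

In a cusp, write the $k$th mode of $u$ as $e^{r/2}u_k(r)$. For $r\ge2\Lambda$ we have $u_k''=((2\pi k/l)^2e^{2r}-\sigma^2)u_k$, so $(|u_k|^2)''\ge h^{-2}|u_k|^2$ if $k\ne0$. Since $|u_k|^2$ is integrable, this gives $|u_k(r+s)|^2\le e^{-s/h}|u_k(r)|^2$ for $s\ge0$. Thus on $\{r\ge3\Lambda-40\}$ the function $u$ is a multiple of $e^{(1/2+i\sigma)r}$, up to $\Oh(h^\infty)\|u\|_{-50}$.

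In a funnel we use \eqref{e:funnel}, \eqref{e:kernel}, and the elliptic estimate
\[
\|[\Delta,\chi_F]u\|\le Ch^{-1}\|u\|_{-50}+C\|f\|.
\]
These facts prove \eqref{e:ends1}. They also show that on $\{|r-r_2|\le40\}$ the function $u$ is, up to $\Oh(\|f\|)$, a superposition of Lagrangian states with phases $d(\cdot,z')/h$, where $r_1\le r(z')\le r_1+1$. By the convexity of $r$ and Clairaut's relation, geodesics from such $z'$ arrive there with $\dot r\ge1/2$, and this remains true at later times.

So in both kinds of end, the wavefront set of the main part of $(1-\zeta)u$ leaves $\supp\zeta$ within time $3$. This proves \eqref{e:ends2}.

Put $T=e^{i\omega^2/2h}\zeta M$. By \eqref{e:Mu},
\[
\zeta u=T\zeta u+T(1-\zeta)u+e,\qquad \|e\|\le C\|f\|+\Oh(h^\infty)\|u\|_{50}.
\]
Fix an integer $q\ge4/\beta_2$ and iterate $qn$ times:
\[
\zeta u=T^{qn}\zeta u+\sum_{j=1}^{qn}T^j(1-\zeta)u+\sum_{j=0}^{qn-1}T^je.
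\]
By \eqref{e:power} and the choice of $\beta$ we have $\|T^{qn}\|\le h^2$. By \eqref{e:contr}, all the powers of $T$ which occur are $\Oh(h^{-C})$. In the first sum the terms $j=1,2$ vanish on $X_{-50}$, and the other terms are bounded by \eqref{e:ends2}. Hence
\[
\|u\|_{-50}\le2h^2\|u\|_{50}+Ch^{-C}\|f\|.
\]
With \eqref{e:ends1} this gives $\|\chi R(\sigma)\chi\|\le Ch^{-N}$ for small $h$, where $N$ does not depend on $\chi$. The bound holds off a discrete set, so there are no poles.

To obtain \eqref{e:main} we interpolate with \eqref{e:upper}, as in \cite{Bu}. Let $M_0=(N+1)/\beta$ and let $\sigma_0>0$ be large. On the boundary of the rectangle $|\re\sigma-\sigma_0|\le\sigma_0/2$, $-\beta\le\im\sigma\le1/\log\sigma_0$, the operator
\[
e^{-(\sigma-\sigma_0)^2}\sigma_0^{-iM_0\sigma}\chi R(\sigma)\chi
\]
has norm at most $C\sigma_0^{-1}\log\sigma_0$. The maximum principle gives \eqref{e:main} for $\re\sigma=\sigma_0$.
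\end{proof}

\section{Model problem on the line}\label{s:model}

A \emph{tent function} is the distance function to a nonempty closed subset of $\R$. Its \emph{excursions} are the components of the set where it is positive. The \emph{height} of an excursion is half its length, and the \emph{top} of a bounded excursion is its midpoint. A tent function \emph{ascends} on an interval if its derivative is $1$ there, and \emph{descends} if the derivative is $-1$. On any interval where it is positive it has the form $c-|t-t_0|$.

A \emph{cusped set of depth $T$} is a set $\cX\subset\R$ together with a measurable family of tent functions $H_x$, $x\in\R$, such that the following hold for all $t,\ell\ge0$.
\begin{enumerate}[(i)]
\item If $|x-x'|\le e^{-t}$, then $|H_x(t)-H_{x'}(t)|\le C_0$.
\item If $|x-x'|\le e^{-t}$, and if $H_x$ and $H_{x'}$ ascend and are at least $C_0$ on $[t,t+\ell]$, then $|x-x'|\le C_0e^{-t-\ell}$.
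\item For each $S$ there is $\nu_S>0$ with the following property. If $x\in\cX$, $H_x(t)\le S$ and $t\le T-1/\nu_S$, then $[x-e^{-t},x+e^{-t}]$ contains an interval of length $\nu_Se^{-t}$ disjoint from $\cX$.
\item Let $x\in\cX$, and let $H_x$ have an excursion with top $t\ge C_0$ and height $L\ge C_0$. Suppose that $\ell\le L/C_0$ and $t+L+\ell\le T-C_0$, and put $I=\{|x'-x|\le e^{-t-0.4L}\}$. Then there is $\theta\in C^2(I;\R)$ with
\[
|\theta'|\le C_0e^{t+L},\qquad|\theta''|\ge e^{2t+L}/C_0,
\]
such that $\theta(\cX\cap I)$ is covered, modulo $1$, by $C_0e^{(1-c_0)\ell}$ arcs of length $e^{-\ell}$.
\end{enumerate}
These properties pass to subsets of $\cX$. The constants in this section depend only on $C_0$, $c_0>0$ and the $\nu_S$, unless we say otherwise.

Let $\cX$ and $\cY$ be cusped sets, with tent functions $H_x$ and $H_y$, and put $\widehat H_y(t)=H_y(\Lambda-t)$. An interval $J=[t_-,t_+]\subset[0,\Lambda]$ is a \emph{window} if $\cX$ has depth at least $t_+$ and $\cY$ has depth at least $\Lambda-t_-$. Write $\cX(\eps)$ for the closed $\eps$-neighborhood of $\cX$, and let $\cF_h$ be the unitary operator with kernel $(2\pi h)^{-1/2}e^{-ixy/h}$. Define
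\[
\cN(J)=\big\|\one_{\cX(e^{-t_+})}\cF_h^{-1}\one_{\cY(he^{t_-})}\big\|_{L^2(\R)\to L^2(\R)}.
\]
This quantity is at most $1$. It decreases when $J$ grows, and it is subadditive in $\cX$ and in $\cY$. It is unchanged if we exchange $\cX$ with $\cY$ and $t$ with $\Lambda-t$.

We prove two estimates. The first applies when all excursions are short compared with the window.

\begin{prop}\label{p:low}
There are $\kappa,c,C>0$ such that $\cN(J)\le Ce^{-c|J|}$ for every window $J$ on which $H_x,\widehat H_y\le\kappa|J|$ for all $x\in\cX$ and $y\in\cY$.
\end{prop}

The second obtains a gain from one long excursion. Fix $\eta=10^{-3}$, and let $H$ and $\widehat H$ be tent functions. An excursion of $H$ with top $t_*$ and height $L$ is \emph{dominant} if $t_*$ lies in no excursion of $\widehat H$ of height greater than $(1+\eta)L$. To such an excursion we associate an interval $J$ as follows.
\begin{enumerate}[(I)]
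\item If $\widehat H(t_*)\le(1-\eta)L$, let $J$ be one of the twenty equal parts of $[t_*-L,t_*]$ on which $\widehat H(t_+)-\widehat H(t_-)\le(1-\eta)|J|$.
\item If $\widehat H(t_*)>(1-\eta)L$, then $t_*$ lies in an excursion of $\widehat H$ whose top is within $2\eta L$ of $t_*$. Let $J=[t_*+0.48L,\,t_*+1.01L]$.
\end{enumerate}

\begin{prop}\label{p:dom}
There are $c,C>0$ with the following property. Suppose that the interval $J$ associated to a dominant excursion is a window. Suppose that $C_0\le m\le cL$, and that
\[
|H_x-H|\le m,\qquad|\widehat H_y-\widehat H|\le m\qquad\text{on }J
\]
for all $x\in\cX$ and $y\in\cY$. In case {\rm(II)}, suppose also that $t_*\ge L/10$ and that the first inequality holds for $|t-t_*|\le L/10$. Then $\cN(J)\le Ce^{-cL}$.
\end{prop}

\subsection{Localization and covering}

\begin{lem}\label{l:sub}
For $t_1\le t_2\le t_3$ we have
\begin{equation}\label{e:sub}
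\cN([t_1,t_3])\le C\,\cN([t_1,t_2])\,\cN([t_2,t_3]).
\end{equation}
Moreover, with the supremum taken over intervals of lengths $|I|=e^{-t_-}$ and $|I'|=he^{t_+}$,
\begin{equation}\label{e:loc}
\cN(J)\le C\sup_{I,I'}\big\|\one_{\cX(2e^{-t_+})\cap I}\,\cF_h^{-1}\,\one_{\cY(2he^{t_-})\cap I'}\big\|.
\end{equation}
\end{lem}

\begin{proof}
Fix a Schwartz function $\phi$ with $|\phi|\ge1$ on $[0,1]$ and with Fourier transform supported in $[-1,1]$. Tile $\R$ by intervals $I$ of length $e^{-t}$, and let $\phi_I$ be $\phi$ rescaled to $I$. Multiplication by $\phi_I$ enlarges $\supp\cF_hf$ by at most $he^t$, and $\sum_I|\phi_I|^2\le C$. Applying this with $t=t_-$, and then to the adjoint with intervals of length $he^{t_+}$, gives \eqref{e:loc}.

Translating either set does not change the norm. So doubling the radius of a neighborhood changes it by at most a factor of $2$. Now take $t=t_2$, and let $\supp\cF_hf\subset\cY(he^{t_1})$. Summing over the $I$ which meet $\cX(e^{-t_3})$, we get
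\[
\|\one_{\cX(e^{-t_3})}f\|^2\le C\cN([t_2,t_3])^2\sum_I\|\phi_If\|^2.
\]
For these $I$ we have $\sum_I|\phi_I|^2\le C\sum_{k\in\Z}\la k\ra^{-2}\one_{\cX(2e^{-t_2})+ke^{-t_2}}$. This gives \eqref{e:sub}.
\end{proof}

The next proof uses a height function in the manner of Eskin-Margulis-Mozes \cite{EMM}.

\begin{lem}\label{l:cover}
Assume only {\rm(i)--(iii)}. For each $\gamma\in(0,1]$ there are $c,C>0$ such that, if $|I|=e^{-t}$, $t,\ell\ge0$ and $t+\ell\le T$, then
\[
\{x\in\cX\cap I\colon H_x(t+\ell)-H_x(t)\ge-(1-\gamma)\ell\}
\]
is covered by $Ce^{(1-c)\ell}$ intervals of length $e^{-t-\ell}$.
\end{lem}

\begin{proof}
Let $I'$ be an interval of length $e^{-t'}$. If it misses $\cX$, put $Z(I')=0$. Otherwise choose $x'\in\cX\cap I'$ and put
\[
Z(I')=\exp\big(\eps H_{x'}(t')+\eps(1-\gamma/2)t'\big).
\]
We choose constants $S\le S'$ with $e^S,e^{S'}\in\Z$, and then $\eps$, so that $I'$ can be divided into $e^S$ or $e^{S'}$ equal parts on which the mean of $Z$ is at most $Z(I')$.

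If $H_{x'}(t')>2S$, use $e^S$ parts. For large $S$, every $H_x$ with $x\in I'$ is at least $C_0$ on $[t',t'+S]$. By (ii), the $x$ for which $H_x$ ascends on $[t',t'+\gamma S/8]$ meet a fraction $\Oh(e^{-\gamma S/8})$ of the parts. On those parts the value of $H$ in the definition of $Z$ changes by at most $S+C_0$. On the other parts it changes by at most $-(1-\gamma/4)S+C_0$. For large $S$ the mean of these upper bounds is less than $-(1-\gamma/2)S$, so the claim holds for small $\eps$.

If $H_{x'}(t')\le2S$, use $e^{S'}$ parts, where $S'\ge2/\nu_{2S}$. If $t'\le T-S'$, then $Z$ vanishes on one part by (iii). On the others it grows by a factor of at most $e^{\eps(2S'+C_0)}$. Again the claim holds for small $\eps$.

Starting from $I$, subdivide as long as $t'\le t+\ell-S'$. On every final interval which meets the set in the statement, $Z\ge Z(I)e^{\eps\gamma\ell/2}/C$. So these intervals have total length at most $Ce^{-\eps\gamma\ell/2}|I|$.
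\end{proof}

\subsection{Long excursions}
We use the following elementary fact. If one tent function ascends on $[t_1,t_2]$ and another is within $m$ of it there, then the second ascends and is at least $m$ on $[t_1+2m,t_2-2m]$. The same holds for descents.

\begin{proof}[Proof of Proposition \ref{p:dom} in case {\rm(I)}]
Shrink $J$ by $2m$ at each end. Then every $H_x$, $x\in\cX$, ascends on $J$. By (ii), the first set in \eqref{e:loc} has measure at most $Ce^{-t_+}$. For $y\in\cY$ we have
\[
H_y(\Lambda-t_-)-H_y(\Lambda-t_+)\ge-(1-\eta/2)|J|.
\]
By Lemma \ref{l:cover}, the second set in \eqref{e:loc} has measure at most $Ce^{-c|J|}he^{t_+}$. The Hilbert-Schmidt bound now gives $\cN(J)^2\le Ce^{-c|J|}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dom} in case {\rm(II)}]
Put $\ell=L/\max\{2C_0,1000\}$, and shrink $J$ so that
\[
t_-=t_*+0.48L+2m,\qquad t_+=t_*+L+2\ell.
\]
Let $\cX'\subset I$ and $\cY'\subset I'$ be the two sets in \eqref{e:loc}.

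The function $\widehat H$ descends on $[t_*+2\eta L,\,t_*+(1-\eta)L]$. So every $\widehat H_y$, $y\in\cY$, descends and is at least $C_0$ on $[t_-,\,t_*+(1-2\eta)L]$. Divide $I'$ into intervals of length $he^{t_*+(1-2\eta)L}$ and apply (ii) to each. This gives
\begin{equation}\label{e:Ysmall}
|\cY'|\le Ce^{2\ell+2\eta L}\,he^{t_-}.
\end{equation}

We may assume that $\cX'\ne\varnothing$. Choose $x\in\cX$ within $3e^{-t_+}$ of $I$. Then $H_x$ has an excursion with top $t_*+\Oh(m)$ and height $L+\Oh(m)$. The interval in (iv) contains $I(3|I|)$, and $e^{-t_+}|\theta'|\le e^{-2\ell+\Oh(m)}$. Thus $\theta(\cX')$ is covered modulo $1$ by $Ce^{(1-c_0)\ell}$ arcs of length $e^{-\ell}$. Adding up multiples of Fej\'er kernels centered on these arcs, we get a trigonometric polynomial
\[
W(\theta)=\sum_{|k|\le e^\ell}W_ke^{2\pi ik\theta}\ge0
\]
with $W\ge1$ on $\theta(\cX')$ and $|W_k|\le W_0\le Ce^{-c_0\ell}$.

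By van der Corput's second derivative test, for all $k\ne0$ and $\xi\in\R$,
\[
\Big|\int_Ie^{2\pi ik\theta(x)+ix\xi}dx\Big|\le C\sup_I|\theta''|^{-1/2}\le Ce^{-t_*-L/2+\Oh(m)}.
\]
Let $\|f\|=1$ and $\supp\cF_hf\subset\cY'$, so that $\|\cF_hf\|_{L^1}^2\le|\cY'|$. Expand $|f|^2$ in terms of $\cF_hf$ in the terms with $k\ne0$. Using \eqref{e:Ysmall}, we obtain
\[
\begin{split}
\int_{\cX'}|f|^2\le\int_IW(\theta(x))|f(x)|^2dx
&\le W_0+Ce^\ell h^{-1}|\cY'|\,e^{-t_*-L/2+\Oh(m)}\\
&\le Ce^{-c_0\ell}+Ce^{3\ell+2\eta L-0.02L+\Oh(m)}.
\end{split}
\]
Since $3\ell+2\eta L\le0.005L$, the right side is at most $Ce^{-cL}$.
\end{proof}

\begin{lem}\label{l:long}
For each $\gamma>0$ there are $L_\gamma,\kappa_\gamma,c,C>0$ with the following property. Let $J$ be a window on which $H_x,\widehat H_y\le\kappa_\gamma|J|$ for all $x\in\cX$ and $y\in\cY$. Suppose that, for each $x\in\cX$, we have $H_x\ge L_\gamma$ on a subset of $J$ of measure at least $\gamma|J|$. Then $\cN(J)\le Ce^{-c|J|}$.
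\end{lem}

\begin{proof}
Let $m\ge C_0$. Sort the points of $\cX$ by the integers $\lfloor H_x(t_-+jm)/m\rfloor$, $0\le j\le|J|/m$, and sort $\cY$ in the same way. There are at most $C^{1+|J|/m}$ pairs of classes. Fix a pair, and let $H$ and $\widehat H$ be the functions of one member of each class. The functions of the other members are within $3m$ of these on $J$.

Consider an excursion of $H$ of height at least $L_\gamma$ which contains a point of $J$ at distance at least $\gamma|J|/4$ from $\partial J$. If it is not dominant, pass to the excursion of $\widehat H$ which contains its top. Continue in this way, exchanging the roles of $H$ and $\widehat H$ each time. The heights grow by a factor of at least $1+\eta$ at each step, and the top moves by at most the new height. If $\kappa_\gamma$ is small, the process therefore stays in $J$ and stops at a dominant excursion of $H$ or of $\widehat H$. Let $t_*$ be its top and $L\ge L_\gamma$ its height. The interval
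\[
J_*=[t_*-2L/\eta,\,t_*+2L/\eta]
\]
lies in $J$ and contains the original excursion. If $L_\gamma/m$ is large, Proposition \ref{p:dom} and its symmetric version give $\cN(J_*)\le Ce^{-c|J_*|}$ for our pair of classes.

The intervals $J_*$ cover a set of measure at least $\gamma|J|/2$. So we can select disjoint ones of total length at least $\gamma|J|/4$. Apply \eqref{e:sub}, using $\cN\le1$ between the selected intervals. If $L_\gamma$ is large, the constants are absorbed, and our pair of classes has $\cN(J)\le e^{-c\gamma|J|}$ with $c$ independent of $m$. It remains to choose $m$ large, then $L_\gamma$, and to sum over the classes.
\end{proof}

\subsection{A compactness argument}
Beurling's gap theorem \cite[\S VII.A]{K} concerns a finite complex measure on $\R$ which has no mass on intervals $(a_k,b_k)$, where $0<a_1<b_1<a_2<\dots\to\infty$ and $\sum(b_k-a_k)^2/a_k^2=\infty$. It says that if the Fourier transform of the measure vanishes on an interval, then the measure is zero.

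We say that a tempered distribution \emph{has long gaps} if, for some $\nu>0$ and some sequence $R_k\to\infty$, it vanishes on an interval of length $\nu R_k$ in each $[-R_k,R_k]$. Then
\begin{equation}\label{e:beurling}
\text{if $G$ and its Fourier transform both have long gaps, then $G=0$.}
\end{equation}
Indeed, take nonzero $\phi_1,\phi_2\in C_0^\infty(\R)$ with small supports near $0$. After a reflection if necessary, Beurling's theorem applies to the Schwartz function $\widehat\phi_1\cdot(\phi_2*G)$. Since $\widehat\phi_1$ is entire, $\phi_2*G=0$ for all such $\phi_2$.

\begin{lem}\label{l:soft}
For each $\eps>0$ there are $\kappa',\ell_0>0$ such that $\cN(J)\le\eps$ for every window $J$ with $|J|\ge\ell_0$ on which $H_x,\widehat H_y\le\kappa'|J|$ for all $x\in\cX$ and $y\in\cY$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of $h,\cX,\cY,J$ with $|J|\to\infty$, with all these functions $o(|J|)$ on $J$, and with $\cN(J)>\eps$. We omit the index and pass to subsequences freely.

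\emph{Step 1: almost perfect concentration.} Take $\|f\|=1$ with $\supp\cF_hf\subset\cY(he^{t_-})$ and $\|\one_{\cX(e^{-t_+})}f\|\ge\eps$. Divide $J$ into $q$ equal parts, where $q\to\infty$ so slowly that $|J|/q\to\infty$ and the tent functions are $o(|J|/q)$. For one of the parts $[t_1,t_3]$, the integral of $|f|^2$ over $\cX(e^{-t_1})\setminus\cX(e^{-t_3})$ is at most $1/q$. Let $t_2$ be its midpoint.

Let $\Psi$ be the convolution of $\one_{\cX(e^{-t_1}/2)}$ with $e^{t_2}\phi(e^{t_2}\cdot)$, where $\phi$ is a Schwartz function of integral $1$ with Fourier transform supported in $[-1,1]$. Then $\Psi$ is bounded, $\Psi=1+o(1)$ on $\cX(e^{-t_3})$, and $\Psi=o(1)$ off $\cX(e^{-t_1})$. Replace $f$ by $\Psi f/\|\Psi f\|$ and $J$ by $[t_2,t_3]$. We now have
\[
\|f\|=1,\qquad\supp\cF_hf\subset\cY(2he^{t_-}),\qquad\|\one_{\cX(e^{-t_+})}f\|\to1.
\]
By (i), on $J$ the tent functions of points of these two neighborhoods are within $\Oh(1)$ of those of nearby points of $\cX$ and $\cY$.

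\emph{Step 2: random points.} Let $t$ be uniformly distributed in $J$. Let $x$ and $y$ have densities $|f|^2$ and $|\cF_hf|^2$, each of them independent of $t$. Put $L=L_{1/2}+C$ with $C$ large. If $\Pp(H_x(t)\le L)\to0$, then $f$ concentrates on the $e^{-t_+}$-neighborhood of a subset of $\cX$ to which Lemma \ref{l:long} applies with $\gamma=1/2$. This is impossible, so we may assume
\[
\Pp(H_x(t)\le L)\ge p>0.
\]
Say that $x$ is \emph{falling} if $H_x(t)>L$ and $H_x'(t)=-1$. Say that $y$ is falling if the same holds for $H_y$ at $\Lambda-t$. Every excursion is symmetric, and those cut by $\partial J$ occupy a length $o(|J|)$ of $J$. Hence
\[
\Pp(x\text{ is falling})\le\frac{1-p}2+o(1),\qquad \Pp(y\text{ is falling})\le\frac12+o(1).
\]
However $x$ and $y$ are coupled, with probability at least $p/3$ neither is falling.

We couple them as follows. For $z=(x',y')\in\R^2$ put
\[
f_{t,z}(u)=e^{-t/2}e^{-iy'(x'+e^{-t}u)/h}f(x'+e^{-t}u).
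\]
The ordinary Fourier transform of $f_{t,z}$ at $\xi$ is $(he^t)^{1/2}\cF_hf(y'+he^t\xi)$ times a unimodular factor. Let $\phi_0,\phi_1,\dots$ be the Hermite basis, and put
\[
V=\la f_{t,z},\phi_0\ra,\qquad\|G\|_*^2=\sum_k\la k\ra^{-2}|\la G,\phi_k\ra|^2.
\]
By Plancherel's theorem, $\int|\la F_{t,z},\phi_k\ra|^2dz=2\pi h\|F\|^2$ for all $F\in L^2$. Given $t$, let $z$ have density $|V|^2/(2\pi h)$. Then the law of $x'$ is $|f|^2$ convolved with a Gaussian of width $e^{-t}$. The law of $y'$ is $|\cF_hf|^2$ convolved with a Gaussian of width $he^t$. So we can realize $x$ and $y$ on the same probability space in such a way that $e^t(x-x')$ and $(y-y')/(he^t)$ have fixed Gaussian laws. For any sets $B=B(t)$ we have
\begin{equation}\label{e:expect}
\mathbb E\big(\|(\one_Bf)_{t,z}\|_*^2/|V|^2\big)\le C\,\Pp(x\in B),
\end{equation}
and the same holds for cutoffs of $\cF_hf$, with $y$ in place of $x$.

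Let $B_0$ be the complement of $\cX(e^{-t_+})$. For $1\le j\le\log_4|J|$, let $B_j$ be the set of points whose tent function has an excursion of length at least $4^j$ with its top or an endpoint in $[t-j,t+j]$. Then $\Pp(x\in B_0)\to0$. Averaging in $t$ for fixed $x$ gives $\Pp(x\in B_j)\le Cj4^{-j}$.

By \eqref{e:expect} and Markov's inequality, there are constants $C$ and $j_0$ such that, for each term of the sequence, we can choose one outcome $(t,z,x,y)$ with the following properties:
\begin{itemize}
\item $\dist(t,\partial J)\ge|J|/C$ and $\|f_{t,z}\|_*\le C|V|$;
\item $x$ is not falling, $e^t|x-x'|\le C$, and $x\notin B_j$ for $j=0$ and for $j\ge j_0$;
\item $\|(\one_{B_0}f)_{t,z}\|_*=o(|V|)$, and $\|(\one_{B_j}f)_{t,z}\|_*\le C2^{-j/2}|V|$ for $j\ge1$;
\item the analogues of the last two items hold for $y$ and $\cF_hf$.
\end{itemize}

\emph{Step 3: the limit.} Along a subsequence, $f_{t,z}/V$ converges to a tempered distribution $G$ with $\la G,\phi_0\ra=1$, and $e^t(x-x')\to u_0$. We show that $G$ has long gaps.

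Suppose first that $H_x(t)$ stays bounded. Then we may assume that $H_x(t+\cdot)$ converges locally uniformly to a tent function. The limit has no unbounded excursion, because $x\notin B_j$ for all $j\ge j_0$. So it vanishes at points $-s_k\to-\infty$. Fix $k$, and apply (iii) at time $t-s_k$ to a point of $\cX$ next to $x$. We get an interval in $B_0$ of length $\nu e^{s_k-t}$ within distance $2e^{s_k-t}$ of $x$, with $\nu$ independent of $k$. By a diagonal argument the rescaled intervals converge for every $k$. Since $(\one_{B_0}f)_{t,z}/V\to0$, the distribution $G$ vanishes on their limits.

Suppose next that $H_x(t)\to\infty$, and fix a large $j$. Since $x$ is not falling and $x\notin B_j$, the function $H_x$ eventually ascends on $[t-j,t+j]$. Let $|x''-x|\le e^{j/2-t}$ and $x''\notin B_j$. By (i), $H_{x''}$ is large on $[t-j,t+j]$, and so it is monotone there. By (i) at the times $t-j$ and $t-j/2$, it ascends. By (ii), $|x''-x|\le C_0e^{-t-j}$. Consequently, on the set $C_0e^{-j}<|u-u_0|<e^{j/2}$, the distribution $G$ agrees with one whose norm $\|\cdot\|_*$ is at most $C2^{-j/2}$. Letting $j\to\infty$ gives $\supp G\subset\{u_0\}$.

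In both cases $G$ has long gaps. The same argument applied to $y$ shows that its Fourier transform has long gaps. This contradicts \eqref{e:beurling}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:low}]
Let $C'$ be the constant in \eqref{e:sub}, and apply Lemma \ref{l:soft} with $\eps=(4eC')^{-2}$. We may assume $\kappa'\le1$. Put $\gamma=\kappa'/16$, $\kappa=\kappa_\gamma$, and $\ell=\max\{\ell_0,2L_\gamma/\kappa'\}$. We may assume $|J|\ge\ell$. Divide $J$ into $q$ blocks with lengths in $[\ell,2\ell]$.

Call a block \emph{high} for $x$ if $H_x>\kappa'\ell$ somewhere on it, and likewise for $y$ with $\widehat H_y$. In that case $H_x\ge L_\gamma$ on a part of the block of length $\kappa'\ell/2$. So Lemma \ref{l:long} handles the points of $\cX$ with at least $q/4$ high blocks. By symmetry it also handles such points of $\cY$.

Sort the remaining points by their sets of high blocks. This gives at most $4^q$ pairs of classes. For each pair, at least $q/2$ blocks are high for neither class, and Lemma \ref{l:soft} applies on these. By \eqref{e:sub}, the total contribution is at most $(4C')^q\eps^{q/2}=e^{-q}$.
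\end{proof}

\section{Surviving geodesics on a horocycle}\label{s:sets}

Fix $v\in S\tX$, a number $T\ge0$, a sequence $i_k\in\{0,1\}$, and times $s_k=s_0+k\lambda$, $k\ge0$, where $s_0\in[0,3]$ and $\lambda\in[1/3,3]$. Let $\cX_\delta$ be the set of $x$ such that $v(x,s_k)$ lies over the $\delta$-neighborhood of $\supp\zeta_{i_k}$ for every $k$ with $\tau(x,s_k)\le T$.

\begin{prop}\label{p:cusped}
With the functions $H_x$ of \eqref{e:ht}, the set $\cX_{\delta_0}$ is a cusped set of depth $T$. The constants are independent of $h$ and of the data just fixed.
\end{prop}

\begin{proof}[Proof of {\rm(i)--(iii)}]
We prove these for the larger set $\cX_{2\delta_0}$. Choose $s$ with $\tau(x,s)=t$. Property (i) follows from \eqref{e:dist} and \eqref{e:ht}.

In (ii), the vectors $v(x,s)$ and $v(x',s)$ are a bounded distance apart. If $C_0$ is large, they lie over the same lift of a cusp. Both geodesics rise for a time at least $\ell-\Oh(1)$. So for time $\ell$ each stays within a bounded distance of the vertical ray from its starting point. Thus $v(x,s+\ell)$ and $v(x',s+\ell)$ are a bounded distance apart, and \eqref{e:conv} gives (ii).

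In (iii), the vector $v(x,s)$ projects to a compact subset of $SX$ which depends only on $S$. By Lemma \ref{l:hole} and \eqref{e:dist}, there are $k$ with $s\le s_k\le s+C_S$ and $x'$ with $|x'-x|\le e^{-t}/2$ such that $v(x',s_k)$ lies over $O_{i_k}$. If $\nu_S$ is small, then by \eqref{e:holes} no point within $\nu_Se^{-t}$ of $x'$ belongs to $\cX_{2\delta_0}$.
\end{proof}

\begin{proof}[Proof of {\rm(iv)}]
Let $s_-$ and $s_+$ be the times at which the geodesic of $v(x)$ begins and ends the excursion. Identify the lift of the cusp with $\{\im z>1/l\}\subset\Hh^2$, in such a way that its stabilizer is generated by $z\mapsto z+1$ and $v(x,s_-+1)$ lies over the imaginary axis. For $x'\in I$, let $\theta(x')\in\R$ be the forward endpoint of the geodesic \emph{of $\Hh^2$} tangent to $v(x',s_-+1)$. Put $\mu=1/\theta$. Then $|\mu(x)|\asymp e^{-L}$.

Let $\varsigma$ be arclength on the horocycle $v(\cdot,s_-+1)$. By \eqref{e:dtau} and \eqref{e:dist}, on $I$ we have
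\[
\varsigma'\asymp e^{t-L},\qquad\varsigma''=\Oh(e^{t-L}+e^{2t-2L}).
\]
The function $\mu$ is a smooth submersion on $S\Hh^2$ near the upward vectors in question, and its level sets are the weak stable leaves of $\Hh^2$. Our horocycle is uniformly transversal to these, since $k^u>0$. It is bounded in $C^2$ as a curve in $S\Hh^2$, since $k^u$ is Lipschitz. So $|d\mu/d\varsigma|\asymp1$ and $d^2\mu/d\varsigma^2=\Oh(1)$. Since $\varsigma$ varies by $\Oh(e^{-1.4L})$ on $I$,
\begin{equation}\label{e:mu}
\mu(x')/\mu(x)=1+\Oh(e^{-0.4L}).
\end{equation}
Therefore $|\theta'|\asymp e^{t+L}$. In the formula
\[
\theta''=2(\mu')^2/\mu^3-\mu''/\mu^2,
\]
the first term has size comparable to $e^{2t+L}$, and the second is $\Oh(e^{t+L}+e^{2t})$. This gives the bounds on $\theta$ when $t,L\ge C_0$ and $C_0$ is large.

Inside the cusp the geodesics are semicircles. By \eqref{e:mu}, the logarithms of their radii vary by $\Oh(e^{-0.4L})$ over $I$, and so do the times at which they reach their tops. Hence $v(x',s_+)$ is within $\Oh(e^{-0.4L})$ of the downward unit vector at $\theta(x')+i/l$. Also $\tau(x',s_+)=t+L+\Oh(1)$. If $\ell\le L/C_0$ and $C_0$ is large, the orbits of these two vectors stay within $e^{-0.2L}$ of each other for an expansion time $\ell$. Their expansion times agree up to $\Oh(1)$.

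The downward vectors along $\{\im z=1/l\}$ form an unstable horocycle in $S\tX$. Let $E$ be the set $\cX_{2\delta_0}$ of this horocycle, defined with depth $\ell$ and with the nonnegative times $s_k-s_+$. We have shown that if $x'\in\cX_{\delta_0}\cap I$, then the downward vector at $\theta(x')+i/l$ corresponds to a point of $E$. The set $E$ is invariant under $z\mapsto z+1$. It satisfies (i)--(iii), and all its tent functions vanish at time $0$. Lemma \ref{l:cover} with $\gamma=1$ and $t=0$ gives the required covering.
\end{proof}

\section{Products of propagators}\label{s:words}

In this section we prove Proposition \ref{p:word}. The constant $C_1$ and a small $\delta>0$ are chosen at the end. Put $m=\lfloor\delta\Lambda\rfloor$, and call the positive multiples of $m$ below $n$ \emph{marks}.

\subsection{Decomposition by profiles}
Let $\psi_1\in C_0^\infty((1/3,3))$ equal $1$ near $[1/2,2]$. To $\rho\in T^*\tX$ with $1/3\le|\rho|\le3$ assign a label $\alpha\in\Z^2$. It consists of the integer parts of $\hgt\rho$ and of the expansion time from $\rho$ to $\Phi_m(\rho)$. If $\delta$ is small, the label varies by $\Oh(1)$ on balls of radius $3h^{0.001}$. Mollify the indicator functions of its level sets at scale $h^{0.001}$, using the Sasaki distance. This gives $\Gamma$-invariant symbols $b_\alpha\in S_{0.001}$ with $\sum b_\alpha=\psi_1(|\xi|)$.

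At each mark $jm$, insert $\sum_\alpha\Op(b_\alpha)$ to the left of $\zeta_{i_{jm}}$ in the product. This changes the product by $\Oh(h^\infty)$. Because of the factors $\zeta_i$, only labels with height at most $3\Lambda+C$ contribute. So there are $\Oh(\Lambda^2)$ labels at each of $\Oh(1)$ marks, and we obtain $h^{-o(1)}$ terms. It is enough to prove $\|A\|\le h^c$ for one such term $A$, with labels $\alpha_j$.

Given a mark $jm$, write $A=A_+A_-$, where $A_-$ contains the first $jm$ factors $M$ and the cutoffs at the mark. For $\rho$ as above let $\rho(x)$ be its unstable horocycle, made of covectors of length $|\rho|$. Let $\cX_\rho$ be the set of $x$ for which the following hold at every step $k\ge1$ whose expansion time is at most $0.645\Lambda$:
\begin{itemize}
\item $\Phi_k(\rho(x))$ lies over the $\delta_0$-neighborhood of $\supp\zeta_{i_{jm+k}}$;
\item if $jm+k=j'm$ is a mark, then $\Phi_k(\rho(x))$ is within $h^{0.001}$ of $\supp b_{\alpha_{j'}}$.
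\end{itemize}
Define $\cY_\rho$ in the same way, using the stable horocycle, $\Phi_{-k}$, and the steps $jm-k$. We only use marks so far from $0$ and $n$ that all these steps exist. By Proposition \ref{p:cusped} and time reversal, $\cX_\rho$ and $\cY_\rho$ are cusped sets of depth $0.645\Lambda$.

Take oriented normal coordinates $(q_1,q_2)$ at the base point of $\rho$ with $\rho=|\rho|dq_1$, and let $(p_1,p_2)$ be the dual coordinates. The \emph{adapted coordinates} at $\rho$ are
\[
w=(x,y,q_1,p_1-|\rho|),\qquad\text{where}\quad(q_2,p_2)=x\,(1,|\rho|k^u)+y\,(1,-|\rho|k^s).
\]
We use half-densities to identify functions near the base point with functions on $\R^2$, and we omit fixed cutoffs to the chart from the notation. The quantizations $\hat x,\hat y$ of $x,y$ satisfy $[\hat x,\hat y]=\pm ih'$, where $h'=h/(|\rho|(k^u+k^s))$. By the Stone-von Neumann theorem, the operator
\[
T_\rho=\one_{\cX_\rho(h^{0.64})}(\hat x)\,\one_{\cY_\rho(h^{0.64})}(\hat y)
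\]
satisfies
\begin{equation}\label{e:Trho}
\|T_\rho\|\le C\,\cN([0.36\Lambda,0.64\Lambda]),
\end{equation}
where $\cN$ is formed from $\cX_\rho$ and $\cY_\rho$. Strictly speaking, $\cN$ is formed with $h'\asymp h$. This changes $\Lambda$ by $\Oh(1)$, which is absorbed in the errors $\Oh(m)$ below.

\begin{prop}\label{p:box}
We have $\|A\|_{L^2(X)\to L^2(X)}\le h^{-o(1)}\sup_\rho\|T_\rho\|+\Oh(h^\infty)$.
\end{prop}

\subsection{Propagation of thin boxes}

\begin{lem}\label{l:packet}
Let $B$ quantize a symbol in $S_{0.335}$ supported within $2h^{0.335}$ of $\rho$. Then, uniformly in $\rho$, and as operators into $L^2(\tX)$,
\[
A_+B\big(1-\one_{\cX_\rho(h^{0.64})}(\hat x)\big)=\Oh(h^\infty),\qquad
A_-^*B^*\big(1-\one_{\cY_\rho(h^{0.64})}(\hat y)\big)=\Oh(h^\infty).
\]
\end{lem}

\begin{proof}
The second estimate is the first with time reversed, so we prove the first.

In adapted coordinates let $g_w$ be the normalized Gaussian centered at $w$, with widths comparable to $h^{0.655}$ in $x$, to $h^{0.345}$ in $y$, and to $h^{1/2}$ in $q_1$ and $p_1$. For $\mathcal B\subset\R^4$ put
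\[
\Pi_{\mathcal B}=(2\pi h)^{-2}\int_{\mathcal B}\la\cdot,g_w\ra g_w\,dw.
\]
Then $0\le\Pi_{\mathcal B}\le\Pi_{\R^4}=1$.

\emph{One step.} Let $U$ be a compactly microlocalized Fourier integral operator of order $0$ which quantizes a map $\Phi$ between two adapted charts. Suppose that, at $w$, the derivatives of $x\circ\Phi$ in the three directions other than $x$ are $\Oh(d)$, where $d\le1$. We claim that
\begin{equation}\label{e:step}
|\la Ug_w,g_{w'}\ra|\le C_N\Big(1+\frac{|x(w')-x(\Phi w)|}{h^{0.655}+dh^{0.345}}+\frac{|w'-\Phi w|}{h^{0.345}}\Big)^{-N}.
\end{equation}
Let $l$ be an affine function vanishing at $\Phi w$. Egorov's theorem and Taylor's formula give
\[
\hat l\,U=U\,\hat l'+\sum_{i,j}U_{ij}\,\hat l_i\hat l_j+hU_0.
\]
Here $l'$ is the linearization of $l\circ\Phi$ at $w$, the $l_i$ are the coordinates centered at $w$, and $U_{ij},U_0$ are operators of the same kind as $U$. Each $\hat l_i$ maps a Hermite function built on $g_w$ to a combination of such functions with coefficients $\Oh(h^{0.345})$. For the coordinate $x$ the coefficients are $\Oh(h^{0.655})$. Iterating the identity gives
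\[
\|\hat l^NUg_w\|\le C_Nh^{0.345N},\qquad
\|(\hat x-x(\Phi w))^NUg_w\|\le C_N(h^{0.655}+dh^{0.345})^N.
\]
The function $g_{w'}$ satisfies the same bounds about $w'$, and \eqref{e:step} follows.

These bounds also hold, with $\Phi$ the identity and $d=0$, when $U$ quantizes a symbol in $S_{0.335}$. In that case $[\hat l,U]$ is $h^{0.665}$ times an operator of the same class.

\emph{The initial box.} Let $I$ be an interval of length $h^{0.65}$ centered at $x_0\notin\cX_\rho$, and put
\[
\mathcal B=\{|x-x_0|\le h^{0.65},\ |w|\le h^{0.333}\}.
\]
For $w\notin\mathcal B$ we have $\|\one_I(\hat x)B^*g_w\|=\Oh(h^\infty\la w\ra^{-\infty})$. This follows from the support of the symbol if $|w|>h^{0.333}$, and from the moment bounds otherwise. Hence
\[
B\one_I(\hat x)=\Pi_{\mathcal B}B\one_I(\hat x)+\Oh(h^\infty).
\]
For the same reasons, $B\one_{\{|x|>2h^{0.333}\}}(\hat x)=\Oh(h^\infty)$. The rest of the complement of $\cX_\rho(h^{0.64})$ is covered by polynomially many intervals $I$. So it is enough to show that $A_+\Pi_{\mathcal B}=\Oh(h^\infty)$ when $|x_0|\le2h^{0.333}$.

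Put $\rho_k=\Phi_k(\rho(x_0))$, and let $t_k$ be the expansion time from $\rho_0$ to $\rho_k$. In the adapted coordinates at $\rho_k$ define
\begin{gather*}
\mathcal B_k=\big\{|x|\le a_k,\quad|y|\le b_k,\quad\big|p_1-|\rho|\big|\le b_k,\quad|q_1|\le(k+1)b_k\big\},\\
a_k=2h^{0.65}e^{t_k}(1+1/\Lambda)^k,\qquad b_k=a_k+h^{0.33}(1+1/\Lambda)^k.
\end{gather*}
In the chart at $\rho$, the point $\rho_0$ has coordinates $(x_0,0,0,0)+\Oh(h^{0.666})$. Since $k^u$ and $k^s$ are Lipschitz, the change to the chart at $\rho_0$ has differential $\mathrm{Id}+\Oh(h^{0.333})$ on $\mathcal B$. So \eqref{e:step} gives $\Pi_{\mathcal B}=\Pi_{\mathcal B_0}\Pi_{\mathcal B}+\Oh(h^\infty)$.

\emph{Iteration.} Between the charts at $\rho_k$ and $\rho_{k+1}$, the differential of $\Phi_1$ at the origin multiplies $x$ by $e^{t_{k+1}-t_k}$ and contracts $y$. It preserves $p_1$ and adds $p_1-|\rho|$ to $q_1$. It therefore maps $\mathcal B_k$ into $(1+1/\Lambda)^{-1}\mathcal B_{k+1}$.

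As long as $t_k\le0.645\Lambda$, we have $k=\Oh(\Lambda)$ and $a_k=\Oh(h^{0.005})$. The diameter $d_k=\Oh(\Lambda b_k)$ of $\mathcal B_k$ then satisfies
\[
d_k^2+d_kh^{0.345}+h^{0.655}\le h^{0.004}a_k,\qquad d_k^2+h^{0.345}\le h^{0.004}b_k.
\]
So the nonlinear part of $\Phi_1$ and the widths in \eqref{e:step} are smaller, by a power of $h$, than the available margins $a_k/\Lambda$ and $b_k/\Lambda$. Let $U_k$ be the next factor $M$ of $A_+$ together with the cutoffs which follow it. Then
\[
U_k\Pi_{\mathcal B_k}=\Pi_{\mathcal B_{k+1}}U_k\Pi_{\mathcal B_k}+\Oh(h^\infty),
\]
uniformly in $k$. At a mark, we use half of the margin for $\Op(b_\alpha)$. There are $\Oh(\Lambda)$ factors, each of bounded norm, so the errors add up to $\Oh(h^\infty)$.

Since $x_0\notin\cX_\rho$, there is $k$ with $t_k\le0.645\Lambda$ such that $\rho_k$ is at distance at least $h^{0.001}$ from the support of one of the cutoffs applied at step $k$. As $d_k\le h^{0.004}$, that cutoff times $\Pi_{\mathcal B_k}$ is $\Oh(h^\infty)$. Hence $A_+\Pi_{\mathcal B}=\Oh(h^\infty)$.
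\end{proof}

\begin{proof}[Proof of Proposition \ref{p:box}]
Let $d\mu(\rho)=h^{-1.34}d\rho$ on $\{1/3\le|\rho|\le3\}$. Using the Sasaki distance, choose a $\Gamma$-equivariant family $B_\rho$, with symbols in $S_{0.335}$ supported within $h^{0.335}$ of $\rho$, such that $\int B_\rho\,d\mu=\Op(\psi_1(|\xi|))$. Choose a similar family $B'_\rho$, with twice the radius, such that $B'_\rho B_\rho=B_\rho+\Oh(h^\infty)$. By Lemma \ref{l:packet},
\[
A_+B_\rho A_-=A_+B'_\rho T_\rho B_\rho A_-+\Oh(h^\infty).
\]
The kernel of the remainder is supported within distance $\Oh(\Lambda)$ of $\rho$. So integrating in $\rho$ and applying \eqref{e:descend} loses only a fixed power of $h$. On $X$ we obtain
\[
A=A_+TA_-+\Oh(h^\infty),\qquad T=\int B'_\rho T_\rho B_\rho\,d\mu(\rho).
\]
The operators $\int B_\rho^*B_\rho\,d\mu$ and $\int B'_\rho(B'_\rho)^*d\mu$ have symbols in $S_{0.335}$, so they are bounded. By the Cauchy-Schwarz inequality, $\|T\|\le C\sup_\rho\|T_\rho\|$ on $L^2(\tX)$. Since $T$ is $\Gamma$-invariant and has bounded range, the same holds on $L^2(X)$. Finally, $\|A_\pm\|\le h^{-o(1)}$ by \eqref{e:contr}.
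\end{proof}

\subsection{Choice of the mark}

\begin{proof}[Proof of Proposition \ref{p:word}]
Let $\tau_j$ be the sum of the expansion times recorded in $\alpha_1,\dots,\alpha_{j-1}$. Consecutive $\tau_j$ differ by an amount comparable to $m$. Let $\widetilde H$ be the piecewise linear function whose value at $\tau_j$ is the height recorded in $\alpha_j$. Its domain is an interval of length at least $n/C$, and $0\le\widetilde H\le3\Lambda+C$. We consider only marks for which $\tau_j$ is at distance at least $\Lambda$ from the ends of this interval.

Let $x\in\cX_\rho$ and $y\in\cY_\rho$ for such a mark. By \eqref{e:us}, \eqref{e:ht} and the definition of the labels,
\begin{equation}\label{e:profile}
|H_x(t)-\widetilde H(\tau_j+t)|\le C_2m,\qquad|H_y(t)-\widetilde H(\tau_j-t)|\le C_2m
\end{equation}
for $0\le t\le0.642\Lambda$. Here $C_2$ is independent of $\delta$, once $\delta$ and $h$ are small.

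If for some mark all the sets $\cX_\rho$ are empty, then $A=\Oh(h^\infty)$ by Proposition \ref{p:box}. So we may assume that this does not happen. Then \eqref{e:profile} shows that $\widetilde H$ is within $C_2m$ of a tent function on each interval of length $\Lambda/2$ at distance at least $2\Lambda$ from the ends. Put
\[
H=\dist(\cdot,\{\widetilde H\le C_2m\}).
\]
We claim that $|H-\widetilde H|\le Cm$ at distance at least $20\Lambda$ from the ends.

Indeed, on a component of $\{\widetilde H>C_2m\}$ each local approximation is positive, so it has the form $c-|t-t_0|$. Suppose two such functions agree up to $\Oh(m)$ on an overlap of length $\Lambda/4$. Then one of the two formulas serves on both intervals, with error $\Oh(m)$. After boundedly many such steps, a single formula serves on any subinterval of length at most $10\Lambda$. By the bound on $\widetilde H$, the component is shorter than this. Since $\widetilde H=C_2m$ at its endpoints, the claim follows.

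Thus \eqref{e:profile} holds with the tent function $H$ in place of $\widetilde H$, and with a larger constant. Put $\widehat H(t)=H(t-\Lambda)$. For $t\in[0.36\Lambda,0.64\Lambda]$ we then have
\[
H_x(t)=H(\tau_j+t)+\Oh(m),\qquad\widehat H_y(t)=\widehat H(\tau_j+t)+\Oh(m).
\]
Let $t_c$ be the center of the domain of $\widetilde H$, and let $\kappa$ be as in Proposition \ref{p:low}.

Suppose first that $H\le\kappa\Lambda/8$ on $[t_c-\Lambda,t_c+\Lambda]$. Choose the mark with $\tau_j=t_c+\Oh(m)$. If $\delta$ is small, Proposition \ref{p:low} applies to the window $[0.36\Lambda,0.64\Lambda]$. By \eqref{e:Trho}, $\|T_\rho\|\le Ch^c$ for all $\rho$.

Otherwise $H$ has an excursion of height at least $\kappa\Lambda/8$ which meets $[t_c-\Lambda,t_c+\Lambda]$. Let $t_*$ be its top. If it is not dominant, replace it by the excursion of $H$ which contains $t_*-\Lambda$, and repeat. Each step multiplies the height by at least $1+\eta$ and moves the top by at most $5\Lambda$. All heights are at most $4\Lambda$, so the number of steps is bounded in terms of $\kappa$. We fix $C_1$ so large that the process stays at distance at least $40\Lambda$ from the ends. It stops at a dominant excursion, with top $t_*$ and height $L\in[\kappa\Lambda/8,4\Lambda]$. Let $J$ be its associated interval.

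In case (I), $|J|\le\Lambda/5$. In case (II), $H$ has a second excursion, of height at least $(1-\eta)L$, whose top is within $2\eta L$ of $t_*-\Lambda$. The two excursions are disjoint, so $(2-\eta)L\le\Lambda+2\eta L$. Hence $L\le0.501\Lambda$ and $|J|=0.53L\le0.27\Lambda$.

Choose the mark for which $\tau_j+\Lambda/2$ is within $\Oh(m)$ of the center of $J$. If $\delta$ is small, then $J-\tau_j\subset[0.36\Lambda,0.64\Lambda]$. In case (II) we also have
\[
t_*-\tau_j=\Lambda/2-0.745L+\Oh(m)\ge L/10.
\]
Finally, take $\delta$ so small that the errors $\Oh(m)$ are at most $c\kappa\Lambda/8$, with $c$ as in Proposition \ref{p:dom}. That proposition then applies to the functions $H(\tau_j+\cdot)$ and $\widehat H(\tau_j+\cdot)$. With \eqref{e:Trho} it gives $\|T_\rho\|\le Ce^{-cL}\le Ch^{c\kappa/8}$ for all $\rho$.

In both cases Proposition \ref{p:box} gives $\|A\|\le h^c$. This proves Proposition \ref{p:word}, and with it the Theorem.
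\end{proof}

\section{Applications}\label{s:app}

\subsection{Wave decay}
Let $f\in H^N(X)$ have compact support, where $N$ is large, and let $u$ solve
\[
(\partial_t^2+2a\partial_t+\Delta-1/4)u=0,\qquad u(0)=0,\quad\partial_tu(0)=f.
\]
Iterating the identity
\[
R(\sigma)f=-\sigma^{-2}f+\sigma^{-2}R(\sigma)(\Delta-1/4-2i\sigma a)f
\]
and using the polynomial bound of \S\ref{s:reduce}, we get $\|\chi R(\sigma)f\|\le C|\sigma|^{-2}\|f\|_{H^N}$ when $|\re\sigma|$ is large and $-\beta\le\im\sigma\le1$. So we can shift the contour in $\chi u(t)=(2\pi)^{-1}\int_{\im\sigma=1}e^{-i\sigma t}\chi R(\sigma)f\,d\sigma$. If $0<\beta'\le\beta$ and there is no resonance with $\im\sigma=-\beta'$, then for $t\ge0$
\[
\Big\|\chi u(t)+i\sum_{\im\sigma_j>-\beta'}\operatorname*{Res}_{\sigma=\sigma_j}e^{-i\sigma t}\chi R(\sigma)f\Big\|_{L^2}\le Ce^{-\beta't}\|f\|_{H^N}.
\]
The sum over resonances is finite by the Theorem. In particular, on a negatively curved surface of finite area with hyperbolic cusps, any nonzero damping makes regular waves decay exponentially on compact sets, apart from finitely many modes.

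\subsection{Local smoothing}
Let $a=0$ and let $X$ have a funnel. On the real axis \eqref{e:main} loses only a logarithm compared with the nontrapping bound. The $TT^*$ argument of \cite{Bu} then gives, for every $\eps>0$,
\[
\int_0^1\|\chi e^{-it\Delta}f\|^2_{H^{1/2-\eps}(X)}\,dt\le C_\eps\|f\|^2_{L^2(X)}.
\]

\end{document}
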